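# Secrecy via Sources and Channels Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prabhakaran, Eswaran and Ramchandran asked for the secret-message and secret-key rates achievable from a memoryless source and an independent memoryless wiretap channel. We prove that no algorithm can approximate either capacity, even to within one bit and even when the eavesdropper has no source observation. Hence there is no single-letter or finite-letter formula with computable cardinality bounds. The same holds for the wiretap channel with noncausal state, the wiretap channel with two eavesdroppers, and the three-receiver broadcast channel with degraded message sets. The main step is a rigidity theorem which shows, for a family of instances, that the best way to couple the channel input to the source is to permute the source bits.

## 1. Introduction

In the model of [1], Alice, Bob and Eve observe $n$ independent copies of a source $(S_A,S_B,S_E)$. Alice has private randomness. She makes $n$ uses of a memoryless broadcast channel to Bob and Eve that is independent of the source. She wants to convey a uniform message $M$ and to agree on a nearly uniform key $K$. Bob must recover both with vanishing error probability, and Eve's information about them must be $o(n)$.

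Let $C_{\rm SM}$ and $C_{\rm SK}$ be the largest message rate and the largest key rate. An *instance* consists of finite alphabets and rational probabilities.

### Previous results

Each resource alone has a single-letter solution: the channel by Wyner and Csiszár–Körner [2], and the source with a one-way public link by Ahlswede–Csiszár and Csiszár–Narayan [3].

For the two together, [1] gives an inner bound that is tight for parallel degraded components, and leaves the general region open. Key capacity is also known in the degraded cases of Khisti–Diggavi–Wornell [4] and the less-noisy cases of Bassi–Piantanida–Shamai [5]. The best general inner bound I know is that of Bunin et al. [6]. It builds on [7] and applies to all wiretap channels with noncausal state.

For wiretap channels with several eavesdroppers [8] and three-receiver broadcast channels [9], bounds and special cases are known.

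On the negative side, particular inner bounds for broadcast channels are known to be suboptimal [10]. Exact solvability of network coding is undecidable [11], but that result does not concern approximation. Approximating capacity is known to be impossible for channels with memory [12]. Agarwal [13] asked whether this can also happen for memoryless networks. To my knowledge that question has remained open.

### New results

Call a quantity *inapproximable* if an oracle that estimates it to within one bit on every instance can be used to solve the halting problem.

**Theorem 1.** Both $C_{\rm SM}$ and $C_{\rm SK}$ are inapproximable, even when Eve has no source observation.

**Theorem 2.** The following quantities of finite memoryless channels are inapproximable:

1. the secret-message and secret-key capacities of a wiretap channel with i.i.d. state known noncausally to the encoder;
2. the secrecy capacity of a wiretap channel with one legitimate receiver and two non-colluding eavesdroppers;
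3. the maximum of $2R_0+R_1$ for a three-receiver broadcast channel, where all receivers decode a message of rate $R_0$ and two of them also decode a message of rate $R_1$.

**Corollary 3.** For none of these quantities is there an algorithm that lists, for every instance, upper bounds converging to the true value.

In particular, none is given by a maximum of information expressions over distributions on alphabets of computably bounded size, subject to finitely many equalities and non-strict inequalities. Indeed, searching finer grids with relaxed constraints approximates any such maximum from above. Thus the inner bounds of [1, 4, 5, 6] are not tight in general, and neither are their $k$-letter versions for any $k$ computable from the instance.

Our converses assume only weak secrecy and our codes have zero leakage, so the choice of secrecy criterion does not matter. The alphabets grow with the instance. The one deep external input is the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick [14, 15], stated in Section 5.

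## 2. Wirings

Logarithms are binary. A *linear observation* of $\xi\in\mathbb F_2^N$ is a pair $O=(\Pi,\Pi\xi)$, where the *pattern* $\Pi$ is a random matrix independent of the data. Entropies and mutual informations are always conditioned on patterns. Define the *deficit*
$$D(O|V)=\mathbb E\operatorname{rank}\Pi-H(O|V),\qquad\text{so that}\qquad D(\xi|V)=N-H(\xi|V).$$
A *$t$-random set* $T$ contains each index independently with probability $t$. The substring $\xi_T$ is then a linear observation. We use two elementary facts.

**(D1)** Deficits of substrings are nonnegative and obey the chain rule, and
$$D(\xi|V)\le D(\xi|V,W)\le D(\xi|V)+H(W|V).$$
Hence $S\mapsto D(\xi_S|V)$ is increasing and supermodular. By a change of basis, a linear observation of $\xi$ has deficit at most that of $\xi$.

**(D2)** For $t$-random $T$, the function $t\mapsto D(\xi_T|V)$ has the increasing derivative $\sum_jD(\xi_j|\xi_{T\setminus j},V)$. It is therefore convex, and
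$$D(\xi_T|V)\le tD(\xi|V),\qquad D(\xi_T|V)\le t\sum_jD(\xi_j|\xi_{T\setminus j},V).$$
The first inequality says that $H(\xi_T|V)\ge tH(\xi|V)$.

A *system* consists of an integer $d$ and two linear observations of a $d$-bit letter, called its source side and its channel side. At block length $n$, put $N=dn$ and let $A,X\in\mathbb F_2^N$. Applying the two sides independently to each letter gives observations $B$ of $A$ and $Y$ of $X$. Write $O=(B,Y)$.

A *wiring* is a permutation $\sigma$ of the $N$ coordinates. Let $D_\sigma(O)$ be the deficit when $A$ is uniform and $X=\sigma A+c$. It equals $I(B;Y)$ and does not depend on the constant vector $c$. Put
$$\Lambda=\sup_{n,\sigma}\frac1nD_\sigma(O)\in[0,d].$$

A system is *$r$-mild* if each side acts on a letter as follows:

- Each bit is revealed independently with probability $1/8$. These are the *base reveals*.
- Independently of the base reveals, some extra linear forms may be revealed. The probability that there are any is at most $r^d$.

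Everything follows from the next two theorems.

**Theorem 4.** There is an absolute rational constant $r\in(0,1)$ such that, for every $r$-mild system, every $n$, and every joint law of $(A,X,V)$,
$$D(O|V)\le n\Lambda+\tfrac14D(A|V)+\tfrac14D(X|V).\tag{1}$$

**Theorem 5.** An oracle that approximates $\Lambda$ to any requested precision, for $r$-mild systems with rational probabilities, solves the halting problem.

## 3. Capacities in terms of $\Lambda$

Fix an $r$-mild system and define the following instance.

- **Source.** Alice sees uniform $A$, Bob sees $B$, and Eve sees nothing.
- **Channel.** Alice sends $(X,X^*)$, each with $d$ bits per letter. Bob receives $U=X+X^*$ and $Y$. Eve receives $Z$, which in each letter is either the letter of $X$ or the letter of $X^*$, chosen by a fair coin that she sees.

**Lemma 6.** If $V$ determines $U$ and $(V,X,X^*)$ is independent of the coins, then $D(X|V)\le D(U)+2I(V;Z)$.

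*Proof.* The half of $(X,X^*)$ that Eve misses has the same deficit as $Z$. So by (D1),
$$2D(Z)\le D(X,X^*)=D(U)+D(X|U)\le D(U)+D(X|V).$$
Given $V$ and the coins, $Z$ is a translate of $X$. Hence $D(X|V)=D(Z|V)=D(Z)+I(V;Z)$. Combine the two relations. ∎

**Proposition 7.** This instance has $C_{\rm SM}=d+\Lambda$.

*Proof. Achievability.* Fix $n$ and $\sigma$. Given a virtual input $(U,W)$, Alice sends $X=\sigma A+W$ and $X^*=X+U$. Eve's observation is uniform whatever the virtual input is. Uniform $(U,W)$ gives Bob mutual information $dn+D_\sigma(O)$. Apply Shannon's coding theorem to this virtual channel.

*Converse.* Put $V=(M,U)$ and $\ell=D(U)+H(U|M)$. Fano's inequality gives
$$H(M)\le I(M;U)+I(M;O|U)+o(n)\le dn-\ell+D(O|V)+o(n).\tag{2}$$
Since $A$ is independent of $M$, we have $D(A|V)\le\ell$. Secrecy gives $I(V;Z)\le H(U|M)+o(n)$, so $D(X|V)\le2\ell+o(n)$ by Lemma 6. Now apply (1). ∎

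**Keys.** Let $k=4d$ and let $a\in[d,2d]$ be rational. Add to Alice's source an independent uniform string $F$ with $k$ bits per letter. Give Bob $F'$, which reveals each bit of $F$ independently with probability $1-a/k\ge1/2$. With $x=d+\Lambda-a$, we claim that
$$C_{\rm SK}-k\le\tfrac43x,\qquad\text{and}\qquad C_{\rm SK}-k\ge x\ \text{ if }x>0.\tag{3}$$

For the lower bound, use the code of Proposition 7, with small maximal error. Send a Slepian–Wolf hash of $F$ at a rate just above $a$, together with fresh random bits. The key consists of $F$ and the fresh bits.

For the upper bound, put $V=(K,U,F')$ and $\ell=D(U)+H(V|K)$. Fano's inequality gives $H(V)\le H(U)+H(F')+D(O|V)+o(n)$. Therefore
$$H(K)\le(d+k-a)n-\ell+D(O|V)+o(n).$$
Lemma 6 again gives $D(X|V)\le2\ell+o(n)$. By (D2),
$$H(F|V)\le H(F|K)-H(F'|K)\le H(F'|K)\le\ell.$$
Since $A$ and $F$ are independent,
$$D(A|V)=I(V;A)\le H(V)-I(V;F)\le H(K)-kn+2\ell.$$
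Applying (1) yields $\frac34(H(K)-kn)\le xn+o(n)$. This proves (3).

**Two eavesdroppers.** There is now no source, and the input is $(A,A^*,X,X^*)$. Bob receives $O$ and $U=(A+A^*,X+X^*)$. One eavesdropper receives $Z$. The other receives the analogous observation of $(A,A^*)$.

The secrecy capacity is $2d+\Lambda$. For achievability, use the same code with Alice drawing $A$ herself. For the converse, (2) holds with $2d$ in place of $d$, and Lemma 6 bounds both $D(A|V)$ and $D(X|V)$ by $2\ell+o(n)$. Apply (1).

**Three receivers.** The input is $(A,X,F)$, where $F$ has $2d$ bits per letter. Let $F'$ reveal each bit of $F$ independently with probability $1/2$. The receivers get $(O,F')$, $(A,F)$ and $(X,F)$. All decode $M_0$, and the last two also decode $M_1$.

We claim that $\max(2R_0+R_1)=3d+2\Lambda$. Put $V=(M_0,F')$ and $\ell=H(F'|M_0)\ge\frac12H(F|M_0)$. Up to $o(n)$,
$$nR_0\le dn-\ell+D(O|V),\qquad nR_1\le H(A,F|M_0)\le2\ell+dn-D(A|V).$$
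The second bound also holds with $X$ in place of $A$. Average these two versions and apply (1) to get the converse.

For achievability, send $M_1$ uncoded as $A$, set $X=\sigma A+W$, and encode $M_0$ in the virtual input $(F,W)$. A uniform virtual input gives the first receiver information $dn+D_\sigma(O)$ and the others at least $2dn$. So all three can decode $M_0$ at any rate below $d+D_\sigma(O)/n$. The last two then know $W$ and recover $A$.

**Proof of Theorems 1 and 2 and Corollary 3.** Grouping $m$ letters into one multiplies each capacity by $m$. One-bit estimates therefore give estimates of any precision.

By the formulas above, these determine $\Lambda$ to any precision. For keys, use (3) and bisection on $a$. Theorem 5 now applies. The model of [1] is a wiretap channel with state $S_A$, which gives part 1 of Theorem 2.

Finally, enumerating wirings gives lower bounds converging to $\Lambda$. Convergent upper bounds on any of the capacities would give convergent upper bounds on $\Lambda$. For keys, list the values of $a$ for which $C_{\rm SK}<k$ has been certified. Then $\Lambda$ would be computable, contradicting Theorem 5. ∎

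## 4. Rigidity and the proof of Theorem 4

Let $P$ be a law of $\xi=(A,X)$. For $s,t\in(0,1)$, let $S$ and $T$ be independent $s$-random and $t$-random sets, and define
$$\Delta_{s,t}(P)=stN+2sD(A)+(s+t)D(X)-D(A_S,X_T).$$
This vanishes on wirings. The next theorem is a converse, with linear error and no dependence on $N$.

**Theorem 8 (rigidity).** There is an absolute constant $L_0$ with the following property. For every $N$ and $P$ there are a finite random variable $V$, permutations $\sigma_V$ and vectors $c_V$ such that
$$X=\sigma_VA+c_V\qquad\text{and}\qquad D(A|V)\le L_0\,\Delta_{1/8,1/8}(P).$$

### 4.1 Theorem 8 implies Theorem 4

It suffices to prove (1) without conditioning, and then average. Let $O_0$ consist of the base reveals, and put $\Gamma(P)=D(O)-D(O_0)$. This is a constant minus $H(O|O_0)$, so it is convex in $P$. Write $\Gamma(\sigma)$ for its value on a wiring with uniform $A$.

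Flag each bit independently with probability $r$, independently of the base reveals. By mildness, we can couple the flags with the patterns so that extra forms occur in a letter only when all its bits are flagged.

Suppose first that $P$ is supported on $X=\sigma A+c$. Then $O_0$ is equivalent to $A_R$ for a random set $R$. The rest of $O$ amounts to a linear observation of $A_{G\setminus R}$, where $G$ is the set of source bits that are flagged or wired to a flagged bit. The set $G$ is independent of $R$ and is $u$-random with $u\le2r$. By (D1) and (D2),
$$\Gamma(P)-\Gamma(\sigma)\le D(A_{G\setminus R}|A_R)\le2rD(A).$$

For general $P$, convexity and Theorem 8 give $\Gamma(P)\le\max_\sigma\Gamma(\sigma)+2rL_0\Delta$, where $\Delta=\Delta_{1/8,1/8}(P)\ge0$. By definition,
$$D(O_0)=N/64+\tfrac14D(A)+\tfrac14D(X)-\Delta,$$
and $D_\sigma(O_0)=N/64$. Adding gives (1) whenever $r\le1/(2L_0)$. ∎

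### 4.2 Two preliminary lemmas

**Lemma 9.** Let $\Delta=\Delta_{s,t}(P)$. Then $D(A)+D(X)\le\Delta/s$. There is also $L=L(s,t)$ such that, for every fixed set $S$, every $u\in[0,1]$ and $u$-random $T$,
$$D(A_S,X_T)\ge u|S|-L\Delta.$$
Consequently $\Delta_{s',t'}\le(L+2/s)\Delta_{s,t}$ for all $s',t'$.

*Proof.* Put $b=D(A)+D(X)$. By (D2) and (D1),
$$D(A_S,X_T)\le D(A_S)+uD(X|A_S)\le D(A_S)+uD(X)+u|S|.$$
Taking $u=t$ and averaging over $s$-random $S$ gives $\Delta\ge sb$.

The display also shows that $e(S,u)=u|S|+b-D(A_S,X_T)$ is nonnegative. It is submodular in $S$ and concave in $u$. For $s$-random $S'$ we have $\mathbb Ee(S',t)\le\Delta+b$.

As in (D2), this expectation is concave in the inclusion probability used inside $S$, and separately in the one used outside $S$. This is the sampling argument of [16]. Concavity and nonnegativity give
$$\mathbb Ee(S',t)\ge s(1-s)\,e(S,t)\ge s(1-s)\,t(1-t)\,e(S,u).\qquad∎$$

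For the rest of Section 4, $\varepsilon$ is a sufficiently small absolute constant, and
$$t=\varepsilon^2,\qquad s=\varepsilon^4,\qquad\eta=t+3s,\qquad\Delta=\Delta_{s,t},\qquad O_*=(A_S,X_T).$$
The letter $L$ denotes constants depending only on $\varepsilon$. The notation $o(1)$ refers to $\varepsilon\to0$, **uniformly in all other quantities**. Norms are $L^2$ norms.

We write individual bits as $\pm1$, and $h$ for binary entropy. A bit $\xi_j$ has $D(\xi_j|V)=\mathbb E\phi(\mathbb E[\xi_j|V])$, where
$$\phi(x)=1-h\Big(\frac{1-x}2\Big)=\sum_{k\ge1}c_kx^{2k},\qquad c_k=\frac1{2k(2k-1)\ln2},\qquad\sum_kc_k=1.$$
Hence
$$c_1x^2\le\phi(x)\le c_1x^2+(1-c_1)x^4\le x^2,\qquad\phi(\rho x)\ge\phi(\rho)\phi(x).\tag{4}$$
The last inequality is Chebyshev's sum inequality.

Call $P$ *contracting* if $I(W;O_*)\le\eta I(W;\xi)$ for every finite random variable $W$ generated from $\xi$.

**Lemma 10.** Every $P$ is a finite mixture of contracting laws whose average $\Delta$ is at most $\Delta(P)$.

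*Proof.* We use the link between convex envelopes and data processing from [17]. By continuity and Carathéodory's theorem, some finite mixture representing $P$ minimizes the average of $\Delta$. Splitting a component according to $W$ changes its $\Delta$ by
$$2sI(W;A)+(s+t)I(W;X)-I(W;O_*).$$
By minimality this is nonnegative, so the component is contracting. ∎

A contracting law satisfies
$$\operatorname{Var}\mathbb E[f|O_*]\le\eta\operatorname{Var}f,\qquad\operatorname{Var}\mathbb E[g|\xi]\le\eta\operatorname{Var}g\tag{5}$$
for every function $f$ of $\xi$ and every randomized function $g$ of $O_*$. For the first inequality, take $W=\pm1$ with $\mathbb E[W|\xi]=\gamma(f-\mathbb Ef)$ and let $\gamma\to0$. The second follows by taking adjoints.

### 4.3 Almost every source bit has a partner

**Lemma 11.** If $P$ is contracting, then for all but $L\Delta$ indices $i$ there is a $j$ with $|\mathbb EA_iX_j|\ge1-o(1)$.

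*Proof.* Let $J=\{j:|\mathbb EX_j|\le\varepsilon\}$. Since $c_1\sum_j(\mathbb EX_j)^2\le D(X)$, we have $|J^c|\le L\Delta$. Obtain $\tilde X$ from $X$ by flipping each bit independently with probability $\varepsilon/2$, and put $\rho=1-\varepsilon$.

For an index $i$ and $0<\tau\le t/2$, define a *probe* $Q$ with the following coordinates:

- one *clean* coordinate for each bit of $\xi$ other than $A_i$, showing that bit with probability $\tau^2$;
- one *noisy* coordinate for each $j\in J$, showing $\tilde X_j$ with probability $\tau$.

A coordinate that shows nothing is blank. The coordinates are independent given $\xi$. The probe can be simulated from $O_*$, so (5) applies to functions of $Q$. Put $m=m_{i,\tau}=\mathbb E[A_i|Q]$.

**Step 1: the probe is informative.** Fix $\tau$. In this step $L$ may also depend on $\tau$. Let $R$ be $\tau^2$-random, and for the rest of this proof let $T$ be a $\tau$-random subset of $J$. For every fixed $S$, Lemma 9 and (D2) give
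$$\sum_{j\in J}D(X_j|A_S,X_{R\setminus j})\ge|S|-L\Delta.$$
Put $\kappa=(1-\tau^2)\phi(\rho)=1-o(1)$. By (D1) and the last inequality of (4),
$$D(\tilde X_{T\setminus R}|A_S,X_R)\ge\kappa\tau|S|-L\Delta.$$
Independent noise does not lower entropy, so $D(\tilde X_{T\setminus R}|X_R)\le D(X)$. Therefore
$$D(A_S|X_R,\tilde X_T)\ge I(A_S;\tilde X_{T\setminus R}|X_R)\ge\kappa\tau|S|-L\Delta.$$
Average over a $\tau^2$-random subset $S$ of an arbitrary set $I$. By (D2), and because conditioning increases deficits,
$$\sum_{i\in I}\mathbb E\phi(m_{i,\tau})\ge\kappa\tau|I|-L\Delta.$$
Taking $I=\{i:\mathbb E\phi(m_{i,\tau})<(1-\varepsilon)\kappa\tau\}$ shows that this set has size at most $L\Delta$.

Choose $\tau_0=\tau_0(\varepsilon)<t/2$ with $(\tau_0/2)\big(t/(2\tau_0)\big)^{1+\varepsilon}>1$. Apply the preceding bound on a geometric grid of ratio $1+\varepsilon$ in $[\tau_0,t/2]$. The grid depends only on $\varepsilon$, and $\mathbb E\phi(m_{i,\tau})$ increases with $\tau$. Also $c_1\sum_i(\mathbb EA_i)^2\le D(A)$. Hence all but $L\Delta$ indices $i$ satisfy
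$$(\mathbb EA_i)^2\le\varepsilon\tau_0,\qquad\mathbb E\phi(m_{i,\tau})\ge(1-o(1))\tau\quad\text{for all }\tau\in[\tau_0,t/2].\tag{6}$$
Fix such an $i$.

**Step 2: at some scale, $m$ is nearly additive.** Let $v(\tau)=\operatorname{Var}m$, a polynomial in $\tau$. By (4) and (6), $(1-o(1))\tau\le v(\tau)\le1$ on $[\tau_0,t/2]$. The choice of $\tau_0$ then forces $\tau v'(\tau)\le(1+\varepsilon)v(\tau)$ at some point of this interval. Fix that $\tau$.

Let $Q_{-k}$ omit coordinate $k$, and put $m_{-k}=\mathbb E[A_i|Q_{-k}]$. Give noisy coordinates weight $\omega_k=1$ and clean ones weight $\omega_k=2$. Since $\mathbb Em^2$ is affine in each reveal probability,
$$\sum_k\omega_k\|m-m_{-k}\|^2=\tau v'(\tau)\le(1+\varepsilon)v.\tag{7}$$

Conditionally on $\xi$, take the orthogonal Hoeffding (Efron–Stein) decomposition $m=\sum_Km^K$ over sets $K$ of probe coordinates. Here $m^\emptyset=\mathbb E[m|\xi]$. Since $m_{-k}$ does not depend on coordinate $k$,
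$$\sum_{K\ni k}\|m^K\|^2\le\|m-m_{-k}\|^2.$$
By (5), $\sum_{K\ne\emptyset}\|m^K\|^2\ge(1-\eta)v$ and $\|m^\emptyset\|^2\le\eta v+\varepsilon\tau_0$. Every nonempty $K$ other than a noisy singleton has total weight at least 2. Comparing with (7) gives
$$\Big\|m-\sum_{j\text{ noisy}}m^{\{j\}}\Big\|^2=o(v).\tag{8}$$

For a noisy coordinate $j$ and $z=\pm1$, define
$$d_j^z=\mathbb E[A_i|Q_{-j},\tilde X_j=z]-m_{-j},\qquad g_j^z=\mathbb E[d_j^z|\xi],$$
$$G_j=g_j^{\tilde X_j},\qquad q_j=\mathbb E[G_j|\tilde X_j].$$
Write $Y^\circ=Y-\mathbb E[Y|\xi]$ for any random variable $Y$. Since $m-m_{-j}=\mathbf 1_{j\in T}\,d_j^{\tilde X_j}$, we have $m^{\{j\}}=(\mathbf 1_{j\in T}G_j)^\circ$ and $\mathbb Eq_j=0$.

Given $Q_{-j}$, each value of $\tilde X_j$ has probability at least $\varepsilon/2$. This is the purpose of the noise. Together with (5) it gives
$$\tau\|G_j-q_j\|^2\le\tau\sum_z\operatorname{Var}g_j^z\le\tau\eta\sum_z\|d_j^z\|^2\le\frac{2\eta}{\varepsilon}\|m-m_{-j}\|^2.$$
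Put $\psi=\sum_{j\in T}q_j$. The variables $(\mathbf 1_{j\in T}(G_j-q_j))^\circ$ are orthogonal, and $\eta/\varepsilon=o(1)$. So (7) and (8) give
$$\|m-\psi^\circ\|^2=o(v).\tag{9}$$

**Step 3: the total weight is one.** Put
$$a_j=\|q_j\|,\qquad\mu=\sum_ja_j^2,\qquad f_j=\mathbb E[q_j|\xi],\qquad f=\sum_jf_j.$$
Then $\|\psi^\circ\|^2=\sum_j(\tau a_j^2-\tau^2\|f_j\|^2)$. By (9), $v=(1+o(1))\tau\mu$, so $\mu\ge1-o(1)$.

For $J'\subseteq J$ write $f'=\sum_{j\in J'}f_j$. Apply (5) to the sum of the $q_j$ over a $t$-random subset of $J'$. This gives $t^2\|f'\|^2\le\eta\big(t^2\|f'\|^2+t\sum_{J'}a_j^2\big)$. As $\eta=(1+o(1))t$,
$$\Big\|\sum_{j\in J'}f_j\Big\|^2\le(1+o(1))\sum_{j\in J'}a_j^2.\tag{10}$$
In particular, $\psi-\psi^\circ=\tau f$ has squared norm $o(v)$, so $\|m-\psi\|^2=o(v)$. Since $\psi$ is a function of $Q$,
$$\tau\,\mathbb E[A_if]=\mathbb E[A_i\psi]=\mathbb E[m\psi]=(1+o(1))\tau\mu.$$
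But $\mathbb E[A_if]\le(1+o(1))\sqrt\mu$ by (10). Hence
$$\mu=1+o(1),\qquad\mathbb E[A_if]=1+o(1),\qquad\mathbb Em^2=(1+o(1))\tau.\tag{11}$$

**Step 4: one coordinate carries the weight.** This step is in the spirit of the Friedgut–Kalai–Naor theorem [18]. By (4), (6) and (11), $\mathbb Em^4=(1+o(1))\tau$. By (9) and $|m|\le1$,
$$\mathbb E[m^3\psi^\circ]\ge\mathbb Em^4-\|m\|\,\|m-\psi^\circ\|=(1-o(1))\tau.$$
Hölder's inequality now gives $\mathbb E(\psi^\circ)^4\ge(1-o(1))\tau$.

On the other hand, $q_j$ is a centered function of a nearly unbiased bit, so $|q_j|\le(1+o(1))a_j$. Given $\xi$, the summands $\mathbf 1_{j\in T}q_j-\tau f_j$ of $\psi^\circ$ are independent and centered. Therefore
$$\mathbb E(\psi^\circ)^4\le(1+o(1))\Big(\tau\sum_ja_j^4+3\tau^2\mu^2\Big).$$
It follows that $\sum_ja_j^4\ge1-o(1)$. Since $\sum_ja_j^2=1+o(1)$, some $j$ has $a_j=1+o(1)$.

For this $j$, we have $f_j=\pm X_j+o(1)$, and $\|f-f_j\|=o(1)$ by (10). Now (11) gives $|\mathbb EA_iX_j|\ge1-o(1)$. ∎

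### 4.4 The errors have small total entropy

**Lemma 12.** If $P$ is contracting, there are $\sigma$ and $c$ such that $\zeta=X+\sigma A+c\in\mathbb F_2^N$ satisfies $\sum_iH(\zeta_i)\le L\Delta$.

*Proof.* Choose partners by Lemma 11. If $i<i'$ have the same partner, then $D(A_{i'}|A_i)\ge1/2$. By the chain rule there are at most $2D(A)$ such indices $i'$. Discard them, and extend the remaining matching to a permutation.

After permuting and flipping the bits of $X$, we may assume that this permutation is the identity and that the matched correlations are positive. Put
$$\zeta_i=\mathbf 1_{A_i\ne X_i},\qquad\theta_i=\Pr(\zeta_i=1),\qquad\mathsf H=\sum_ih(\theta_i).$$
All but $L\Delta$ of the $\theta_i$ are $o(1)$, so
$$\sum_i\theta_i\le o(1)\,\mathsf H+L\Delta.\tag{12}$$

Let $S$ and $T$ again be $s$-random and $t$-random. Put $\mathcal F_i=(A_{S\setminus i},X_{T\setminus i})$ and $x_i=\|\mathbb E[X_i|\mathcal F_i]\|^2$. The definition of $\Delta$ and (D2) give $D(A_S|X_T)\ge stN-\Delta$. By (D2) again,
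$$tN-\Delta/s\le\sum_iD(A_i|A_{S\setminus i},X_T)=\sum_i\Big[(1-t)D(A_i|\mathcal F_i)+t-tH(\zeta_i|\mathcal F_i,X_i)\Big].\tag{13}$$

We need three estimates. First, $(A_S,X_T)$ is a function of $(X_{S\cup T},\zeta_S)$. So (D1) gives
$$(1-s)(1-t)\sum_iD(X_i|\mathcal F_i)\le D(X_{(S\cup T)^c}|X_{S\cup T},\zeta_S)\le D(X)+s\mathsf H.$$
By (4), $\sum_ix_i\le2s\mathsf H+L\Delta$.

Second, apply (5) to $A_i-X_i$, which has variance at most $4\theta_i$. With (4), this gives
$$D(A_i|\mathcal F_i)\le(\mathbb EA_i)^2+\operatorname{Var}\mathbb E[A_i|\mathcal F_i]\le(\mathbb EA_i)^2+2x_i+8\eta\theta_i.$$

Third, contraction gives $H(\zeta_i|\mathcal F_i)\ge(1-\eta)h(\theta_i)$, while
$$I(\zeta_i;X_i|\mathcal F_i)\le D(X_i|\mathcal F_i,\zeta_i)\le\|\mathbb E[X_i|\mathcal F_i,\zeta_i]\|^2\le x_i+4\theta_i.$$
The last step holds because a $[-1,1]$-valued function of $\zeta_i$ has conditional variance at most $4\Pr(\zeta_i=1|\mathcal F_i)$.

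Substitute these estimates into (13) and use (12):
$$t(1-\eta)\mathsf H\le3\sum_ix_i+(8\eta+4t)\sum_i\theta_i+L\Delta\le(6s+o(t))\mathsf H+L\Delta.$$
Since $s=t^2$, we get $\mathsf H\le L\Delta$ for small $\varepsilon$. ∎

**Proof of Theorem 8.** Let $V_0$ index the mixture in Lemma 10. Apply Lemma 12 to each component, and put $V=(V_0,\zeta)$. Given $V$, the string $X$ is a shifted permutation of $A$. By (D1) and Lemmas 9, 10 and 12,
$$D(A|V)\le D(A|V_0)+H(\zeta|V_0)\le L\Delta_{s,t}(P)\le L_0\Delta_{1/8,1/8}(P).\qquad∎$$

## 5. Proof of Theorem 5

### 5.1 The undecidable problem

A *subgroup test* specifies a finite set $\Sigma$, a finite set $\mathcal W$ of words in the free group on $\Sigma$, and rational acceptance probabilities $\varphi:2^{\mathcal W}\to[0,1]$. Its *sofic value* is
$$\sup_{n,\pi}\ \frac1n\sum_{i=1}^n\varphi\big(\{w\in\mathcal W:w(\pi)i=i\}\big),$$
where $\pi=(\pi_s)_{s\in\Sigma}$ ranges over tuples of permutations of $[n]$.

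**Theorem (Bowen–Chapman–Lubotzky–Vidick; Bowen–Chapman–Vidick [14, 15]).** Approximating the sofic value of a given subgroup test to a given precision is as hard as the halting problem.

For a nonempty set $W$ of nontrivial words, let $\operatorname{fix}_W(\pi)$ be the fraction of points fixed by every word in $W$. By inclusion–exclusion, the sofic value is a computable constant plus
$$\mathrm{val}=\sup_{n,\pi}\sum_Wa_W\operatorname{fix}_W(\pi),$$
with computable rational coefficients $a_W$ of either sign. We build systems whose $\Lambda$ determines $\mathrm{val}$.

### 5.2 The construction

We first build a graph $\mathcal G$. Its vertices are called *colours*, and each edge is a *source edge* or a *channel edge*.

1. Take one *master* vertex for each element of $\Sigma\cup\{0\}$.
2. For each $W$, build a tree $T_W$ with a root and one arm for each word in $W$. Read the word in order of application. For a letter $s$, extend the arm by a source edge to a new vertex of *type* $s$, and then by a channel edge to a new vertex of type $0$. For a letter $s^{-1}$, interchange the two types. Let $e_W$ be the number of edges of $T_W$, and let $K_W$ consist of its root and leaves.
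3. Fix an even integer $g>2\max_We_W$. Join each typed vertex $c$ to the master of its type by two new paths of length $g/2$. One consists of source edges and the other of channel edges. Together they form a cycle $Z_c$.

Any other cycle uses paths attached to two different typed vertices and at least one further edge. So $\mathcal G$ has girth $g$, and the $Z_c$ are its only cycles of length $g$.

Number the colours $1,\dots,d$. They index the bits of a letter. Put
$$\alpha_c=\frac{c\,r^d}{2d^2},\qquad p_c=1-\tfrac78(1-\alpha_c),\qquad q_c=(1-p_c)^2.$$
For a set $C$ of coloured vertices, let $q(C)$ be the product of their $q_c$. For a small rational $\delta>0$, put
$$\kappa=\frac{q(\mathcal G)}{1+\sum_W|a_W|},\qquad\gamma_W=\frac{\kappa\,a_W\,\delta^{g-e_W}}{q(T_W)}.$$

On each side of the system, the extra forms are as follows:

- bit $c$ is revealed with probability $\alpha_c$;
- for each edge $cc'$ belonging to that side, the sum of bits $c$ and $c'$ is revealed with probability $\delta$.

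These events are independent, with one exception. On the source side, for each $W$ and each $R\subseteq K_W$, add
$$\gamma_W(-1)^{|R|}\prod_{c\in K_W}(1-\alpha_c)$$
to the probability that the set of extra bits revealed in $K_W$ is exactly $R$. This leaves every proper marginal unchanged. It multiplies the probability of $R=\emptyset$ by $1+\gamma_W$.

For small $\delta$ all probabilities are nonnegative, and the system is $r$-mild by the union bound.

Below, all implied constants and smallness conditions on $\delta$ are computable from the test and independent of $n$ and the wiring.

**Proposition 13.** There is a computable polynomial $\lambda$ with rational coefficients such that
$$\Lambda=\lambda(\delta)+\kappa\delta^g\,\mathrm{val}+O(\delta^{g+1}).$$

Theorem 5 follows at once: an estimate of $\Lambda$ to precision $\delta^{g+1}$ gives $\mathrm{val}$ to precision $O(\delta)$.

### 5.3 Proof of Proposition 13

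A *wire* is a source bit together with the channel bit matched to it by $\sigma$. Form a random graph on the wires, in which each revealed sum is an *active edge*. Call a wire *marked* if either of its bits is revealed individually. Call a component *unmarked* if it has no marked wire.

Given $O$, the remaining freedom is one bit per unmarked component. Hence
$$D_\sigma(O)=n\lambda_0(\delta)+\Phi(\sigma),$$
where $\Phi(\sigma)$ is the expected number of unmarked components and $\lambda_0$ is a computable polynomial, namely the expected rank per letter minus $d$.

**Step 1: we may assume that $\sigma$ preserves colours.** Suppose that $b$ wires join different colours. The expected number of unmarked wires is
$$\sum_{\text{wires}}(1-p_c)(1-p_{c'})=n\sum_cq_c-\tfrac12\sum_{\text{wires}}(p_c-p_{c'})^2,$$
where $c,c'$ are the colours at the two ends. Reconnect those $b$ wires so that colours are preserved. The $p_c$ are distinct, so this expectation increases by at least $b$ times a positive constant independent of $\delta$.

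Now consider the number of unmarked components minus the number of unmarked wires. It is the same for both wirings once we delete the active edges at the $2b$ affected bits. Each deletion changes it by at most one, and the expected number of deletions is $O(\delta b)$. So for small $\delta$, reconnection does not decrease $\Phi$.

A colour-preserving wiring is a tuple of permutations $\sigma_c$ of $[n]$. The wire $(c,i)$ joins bit $c$ of source letter $i$ to bit $c$ of channel letter $\sigma_c(i)$. The possible edges form an $n$-fold cover of $\mathcal G$:

- a source edge $cc'$ joins $(c,i)$ to $(c',i)$;
- a channel edge $cc'$ joins $(c,i)$ to $(c',\sigma_{c'}^{-1}\sigma_c(i))$.

For a typed vertex $c$, let $\theta_c$ be the fraction of $i$ with $\sigma_c(i)\ne\sigma_{\mathrm{type}(c)}(i)$. The cycle $Z_c$ has exactly $n(1-\theta_c)$ closed lifts of length $g$.

**Step 2: expansion with all $\gamma_W$ set to zero.** Let $u(E)$ be the expected number of unmarked components when the active edge set is $E$. Then
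$$\Phi=\sum_E\delta^{|E|}\hat u(E),\qquad\hat u(E)=\sum_{E'\subseteq E}(-1)^{|E\setminus E'|}u(E').$$
By additivity over components, $\hat u(E)=0$ when $E$ is disconnected. For connected nonempty $E$, it depends only on the coloured graph $E$, and $|\hat u(E)|\le2^{|E|}(|E|+1)$. The degrees are bounded, so there are at most $n\cdot2^{O(k)}$ connected sets of $k$ edges. The terms with $|E|>g$ therefore total $O(n\delta^{g+1})$.

Because $\mathcal G$ has girth $g$, a connected $E$ with at most $g$ edges is one of the following:

- an isomorphic lift of a subtree of $\mathcal G$;
- a closed lift of some $Z_c$;
- a path that goes once around some $Z_c$ without closing.

Each subtree has exactly $n$ lifts, so the first kind contributes the same for all wirings. For each colour $x\in Z_c$, there are $n\theta_c$ paths of the third kind around $Z_c$ with both ends of colour $x$.

To evaluate $\hat u$, condition on the marks and merge all marked vertices into one. Up to a function affine in the edge indicators, the number of unmarked components is the cycle rank of the merged graph. For a path or cycle $E$, the coefficient of the full monomial is therefore 1 if the merged $E$ is a single cycle, and 0 otherwise.

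For a path, this requires both ends and no other vertex to be marked. For a cycle, it requires at most one marked vertex. Thus
$$\hat u(\text{path with ends of colour }x)=q(Z_c)\frac{(1-q_x)^2}{q_x},\qquad\hat u(\text{cycle})=q(Z_c)\Big(1+\sum_{x\in Z_c}\frac{1-q_x}{q_x}\Big).$$
Summing gives
$$\frac\Phi n=\lambda_1(\delta)-\delta^g\sum_c\beta_c\theta_c+O(\delta^{g+1}),\qquad\beta_c=q(Z_c)\Big(1+\sum_{x\in Z_c}(1-q_x)\Big)\ge q(\mathcal G),\tag{14}$$
where $\lambda_1$ is a computable polynomial.

**Step 3: the effect of the $\gamma_W$.** A set $C$ of wires is unmarked with probability $q(C)\prod(1+\gamma_W)$. The product runs over the pairs $(W,i)$ with $K_W\times\{i\}\subseteq C$. Restoring the $\gamma_W$ therefore adds to $\Phi$ the amount
$$\sum_C\Pr(C\text{ is a component})\,q(C)\Big(\prod(1+\gamma_W)-1\Big).\tag{15}$$

The only connected subgraph of $\mathcal G$ that contains $K_W$ and has at most $e_W$ edges is $T_W$. Indeed, a path that leaves $T_W$ and returns has at least $g$ edges. So a connected set $C\supseteq K_W\times\{i\}$ has at least $e_W+1$ wires. Equality holds exactly when $C$ is a lift of $T_W$ whose root and leaves all have index $i$.

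Let $f_W$ be the fraction of $i$ for which such a lift exists. Each of these lifts contributes to (15) the amount
$$\delta^{e_W}(1+O(\delta))\,q(T_W)\gamma_W=\kappa a_W\delta^g+O(\delta^{g+1}).$$

For all other $C$, bound the bracket in (15) in absolute value by $2^{|C|}\sum_{(W,i)}|\gamma_W|$. A given wire lies in a component of $k+1$ wires with probability at most $(O(\delta))^k$, and only $k>e_W$ occurs here. These sets contribute $O(n\delta^{g+1})$ in total.

With $\lambda=\lambda_0+\lambda_1$, we have shown that
$$\frac1nD_\sigma(O)=\lambda(\delta)+\delta^g\Big[\kappa\sum_Wa_Wf_W-\sum_c\beta_c\theta_c\Big]+O(\delta^{g+1}).\tag{16}$$

**Step 4: optimization.** From the masters' permutations, define $\pi_s=\sigma_0^{-1}\sigma_s$. If every $\theta_c$ is zero, then following an arm applies its word, so $f_W=\operatorname{fix}_W(\pi)$. Every tuple $\pi$ arises in this way.

In general, the step along a channel edge $cc'$ of $T_W$ differs from the intended step on a fraction at most $\theta_c+\theta_{c'}$ of the indices. All steps are bijections, so the union bound gives
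$$|f_W-\operatorname{fix}_W(\pi)|\le\sum_{\text{typed }c\in T_W}\theta_c.$$
The trees are disjoint, and $\beta_c\ge\kappa|a_W|$ by (14). Hence the bracket in (16) is at most $\kappa\sum_Wa_W\operatorname{fix}_W(\pi)$, with equality when every $\theta_c$ is zero. Its supremum over $n$ and $\sigma$ is $\kappa\,\mathrm{val}$.

This proves Proposition 13, and completes the proofs of Theorems 1 and 2 and Corollary 3. ∎
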